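\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Ass}[Def]{Assumption}

\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\law}{\mathrm{Law}}
\allowdisplaybreaks

\begin{document}

\title{Optimal Query Complexity for Sampling from Log-Concave Distributions with Irregular Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study sampling from the density proportional to $\exp(-f(x)-\mu|x|^2/2)$ on $\real^d$, where $f$ is convex and $L$-Lipschitz but need not be differentiable. We show that, up to logarithmic factors, $L/\sqrt{\mu}$ evaluations of $f$ and of a subgradient suffice for high accuracy, in every dimension and without a warm start. This is the square root of the previous dimension-free bound, and we prove a matching lower bound for $d\geq L/\sqrt\mu$.
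\end{abstract}

\section{\large Introduction}
Let $f:\real^d\to\real$ be convex and $L$-Lipschitz, let $\mu>0$, and consider the probability measure
\begin{align}\label{target}
\pi(dx)\propto \exp\Big(-f(x)-\frac{\mu}{2}|x|^2\Big)dx .
\end{align}
Such measures arise as Bayesian posteriors with non-smooth losses or priors, and as exponential mechanisms in differential privacy. We ask how many evaluations of $f$ and of a subgradient $g$ are needed to produce one point whose law is within $\varepsilon$ of $\pi$ in total variation.

The usual method is to apply the Euler-Maruyama scheme to the Langevin equation
\begin{align*}
dX_t=-\big(g(X_t)+\mu X_t\big)dt+\sqrt2\,dW_t,
\end{align*}
whose drift is one-sided Lipschitz and discontinuous. For an $L$-Lipschitz convex potential, Durmus, Majewski and Miasojedow \cite{DMM} proved that $O(L^2R^2\varepsilon^{-4})$ steps suffice, where $R$ is the initial Wasserstein distance (see also \cite{CDJB,Lehec}). Bounds which are polylogarithmic in $1/\varepsilon$ come from the proximal sampler of Lee, Shen and Tian \cite{LST}, which was studied for non-smooth potentials in \cite{LC}. For (\ref{target}), Gopi, Lee and Liu \cite{GLL} obtained the bound
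\begin{align}\label{old}
\widetilde O\big(L^2/\mu\big),
\end{align}
where $\widetilde O$ hides logarithmic factors. They need only unbiased estimates of the values of $f$, and for that oracle they proved a nearly matching lower bound. The later methods of Fan, Yuan and Chen \cite{FYC} and of Chen et al. \cite{CCDR} use gradients, but their cost is again quadratic in $L$. To our knowledge, it has remained open whether exact subgradients allow a dimension-free bound better than (\ref{old}). Matching upper and lower bounds in log-concave sampling are known in few cases, see \cite{CDLLN}.

In continuous time, momentum is known to give a square-root speed-up. Cao, Lu and Wang \cite{CLW} and Lu and Wang \cite{LW} proved this in $L^2$. Lu \cite{Lu} proved it in relative entropy by means of optimal transport, and randomized Hamiltonian dynamics are treated in \cite{MSWW,MW}. These results do not bound the number of queries for (\ref{target}), since the dynamics still have to be simulated, and the force is discontinuous.

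The aim of this article is to show that the dimension-free query complexity of (\ref{target}) is
$$\widetilde\Theta\big(L/\sqrt\mu\big).$$
The upper bound is attained by an explicit scheme which starts from a Gaussian vector and uses $O(d)$ arithmetic operations per query. The lower bound holds for all randomized algorithms.

Our analysis resembles the treatment of discontinuous drifts by Ngo and Taguchi \cite{NT}. They divide the error of the Euler-Maruyama scheme into two parts. The first is controlled by the one-sided Lipschitz inequality alone. The second comes from evaluating the drift at finitely many times. It is not small pointwise, and they estimate it in the mean, by integration against a Gaussian bound. Neither step needs a modulus of continuity. A similar division appears here for the discontinuous monotone force which pushes a particle back into the epigraph of $f$. The one-sided inequality is Lemma \ref{Lem_force}. The estimate in the mean is Lemma \ref{Lem_ent}, which is the key step. The density bounds used in \cite{NT} depend on the dimension, whereas we work with relative entropy and reduce the error to a one-dimensional Gaussian integral.

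Section \ref{sec:results} defines the scheme and states the results, and Section \ref{sec:proofs} contains the proofs.

\section{\large Main results}\label{sec:results}

\subsection{Notations and Assumption}
We write $\gamma_k$ for the standard Gaussian measure on $\real^k$, $H(\cdot|\cdot)$ for relative entropy, $W_2$ for the quadratic Wasserstein distance, and $\TV(\rho,\rho')=\sup_E|\rho(E)-\rho'(E)|$. The differential entropy of a density $\rho$, or of a random vector with that density, is $S(\rho)=-\int\rho\log\rho$. The symbol $\e_\xi$ denotes integration in $\xi$ with respect to $\gamma_1$.

\begin{Ass}\label{Ass_1}
The function $f:\real^d\to\real$ is convex and $L$-Lipschitz, and $g$ is a Borel map with $g(x)\in\partial f(x)$ for all $x$. A \emph{query} at $x$ returns $(f(x),g(x))$.
\end{Ass}

\begin{Def}
Consider randomized algorithms which know $d,L,\mu,\varepsilon$, choose their queries adaptively, and for every $(f,g)$ satisfying Assumption \ref{Ass_1} return a point whose law $\rho$ satisfies $\TV(\rho,\pi)\leq\varepsilon$. We denote by $\mathcal N(d,L,\mu,\varepsilon)$ the infimum, over these algorithms, of the worst-case expected number of queries.
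\end{Def}

The substitution $x\mapsto\sqrt\mu\,x$ replaces $(L,\mu)$ by $(L/\sqrt\mu,1)$, and $L$ may always be increased. In the construction below we therefore take $\mu=1$ and $L\geq1$. We fix a parameter $B\geq1$ and set
\begin{align}\label{param}
A=2000,\qquad T=5,\qquad \lambda=3ABL,\qquad \delta=4\lambda Te^{-B^2/2}.
\end{align}
Let $n=d+1$. For $z=(x,s)\in\real^d\times\real$ define
\begin{align*}
\Psi(z)=\frac{|x|^2}{2}+Ls,\qquad U(z)=A\big(f(x)-Ls\big)^+,\qquad G(z)=A\big(g(x),-L\big){\bf 1}_{\{f(x)>Ls\}} .
\end{align*}
The functions $\Psi$ and $U$ are convex, and $G(z)\in\partial U(z)$. If $G(z)\neq0$, then $AL\leq|G(z)|\leq\sqrt2AL$. We put
\begin{align}\label{theta}
\theta(z)=\frac{|G(z)|}{\lambda}\leq\frac1{2B},\qquad \hat G(z)=\frac{G(z)}{|G(z)|},\qquad w(z,v)=\langle v,\hat G(z)\rangle,\quad v\in\real^n,
\end{align}
where $\hat G(z)$ is a fixed unit vector if $G(z)=0$.

For $a\in(1,\infty)$ we introduce a probability measure on $\real^n$ and a probability density on $\real$ by
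\begin{align*}
\Pi_a(dz)=\mathcal Z_a^{-1}e^{-\Psi(z)-a(f(x)-Ls)^+}dz,\qquad q_a(r)=\frac{a-1}{a}e^{-r-ar^-}.
\end{align*}
For $a=\infty$ we set $\Pi_\infty(dz)=\mathcal Z_\infty^{-1}e^{-\Psi(z)}{\bf 1}_{\{U(z)=0\}}dz$ and $q_\infty(r)=e^{-r}{\bf 1}_{\{r\geq0\}}$. Given a law $\rho$ on $\real^d$, let $\rho^a$ be the law of $(X,(f(X)+r)/L)$, where $X\sim\rho$ and $r\sim q_a$ are independent. The next proposition is proved in Section \ref{Appe}.

\begin{Prop}\label{lift}
(i) For $a\in(1,\infty]$ we have $\Pi_a=\pi^a$ and $H(\rho^a|\Pi_a)=H(\rho|\pi)$. In particular, the $x$-marginal of $\Pi_a$ is $\pi$. For finite $a$, $\mathcal Z_a=\frac a{a-1}\mathcal Z_\infty$.\\
(ii) We have $\int U^2d\rho^A\leq1$ and $W_2^2(\rho^A,\Pi_\infty)\leq 6H(\rho|\pi)+12/A$.
\end{Prop}

\begin{Def}\label{scheme}
One \emph{round} of the scheme, started from $X_0\in\real^d$, builds a position $Z_t=(X_t,s_t)\in\real^n$ and a velocity $V_t\in\real^n$ as follows. All random draws are independent.
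\begin{itemize}
\item[(i)] Query $X_0$. Draw $r\sim q_A$ and $V_0\sim\gamma_n$, and set $s_0=(f(X_0)+r)/L$.
\item[(ii)] Between the times of a Poisson process of rate $\lambda$, follow the flow $\Phi_t$ of the equation $\dot z=v$, $\dot v=-\nabla\Psi(z)$.
\item[(iii)] At each Poisson time, with current state $(z,v)$, query $x$ and draw $\xi\sim\gamma_1$. With probability $\min\{1,\theta(z)(w(z,v)-\xi)^+\}$, replace $v$ by
$$v^\xi:=v+(\xi-w(z,v))\hat G(z).$$
We call such a replacement a \emph{jump}.
\item[(iv)] Stop at a random time $\tau$ with density $2(T-t)/T^2$ on $[0,T]$, and return $X_\tau$.
\end{itemize}
We denote the Markov kernel $X_0\mapsto X_\tau$ by $P$.
\end{Def}

\begin{Rem}
The flow $\Phi_t$ is a harmonic oscillation in $x$ and a free fall in $s$, so it is explicit and needs no query. A round costs at most $1+\lambda T$ queries on average.

The components of the scheme have precedents. Lifting a log-concave measure to an epigraph is standard, see for example \cite{KV}. Velocity jumps are the basis of the bouncy particle sampler \cite{BVD}, and they are combined with a Gaussian flow in \cite{BGKR}. Without the truncation at $1$, the rule (iii) belongs to the family of Monmarch\'e, Rousset and Zitt \cite{MRZ}. The truncation fixes the query rate, but $\pi$ is then no longer exactly invariant. Far from equilibrium the normal velocity $w$ need not be of order one, so we cannot discard the truncation as a rare event.
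\end{Rem}

\subsection{Main Results}
The letter $C$ denotes a universal constant. The first theorem describes one round.

\begin{Thm}\label{Main_1}
Let Assumption \ref{Ass_1} hold with $L\geq1$, and let $\mu=1$. For every law $\rho$ on $\real^d$,
\begin{align}
H(\rho P|\pi)&\leq H(\rho|\pi)+\delta,\label{est_1}\\
H(\rho P|\pi)&\leq \frac34H(\rho|\pi)+\frac1{80}+\delta.\label{est_2}
\end{align}
\end{Thm}

By iterating the round we obtain the upper bound.

\begin{Thm}\label{Main_2}
Let $\Lambda=\max\{1,L/\sqrt\mu\}$. For all $d\geq1$ and $\varepsilon\in(0,1/4]$,
\begin{align}\label{est_3}
\mathcal N(d,L,\mu,\varepsilon)\leq C\Lambda\log^{3/2}(\Lambda/\varepsilon)\log(1/\varepsilon).
\end{align}
After rescaling, this bound is attained by repeating the round of Definition \ref{scheme}, started from $\gamma_d$.
\end{Thm}

The power of $\Lambda$ in (\ref{est_3}) cannot be lowered.

\begin{Thm}\label{Main_3}
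If $L/\sqrt\mu\geq4$, then for all $d\geq1$ and $\varepsilon\in(0,1/4]$,
\begin{align*}
\mathcal N(d,L,\mu,\varepsilon)\geq\frac1{80}\min\Big\{d,\frac{L}{\sqrt\mu}\Big\}.
\end{align*}
\end{Thm}

\begin{Rem}
Theorems \ref{Main_2} and \ref{Main_3} determine $\mathcal N$ up to logarithmic factors whenever $d\geq L/\sqrt\mu\geq4$. We do not determine the power of the logarithm, nor the complexity when $d$ is much smaller than $L/\sqrt\mu$. The constants in (\ref{param}) are not optimized.
\end{Rem}

\begin{Cor}\label{Main_4}
Let Assumption \ref{Ass_1} hold, and suppose that $\pi_0(dx)\propto e^{-f(x)}dx$ is a probability measure with $\int|x|^2d\pi_0\leq R^2$, where $R$ is known. Then $\pi_0$ can be sampled within total variation $\varepsilon\in(0,1/4]$ with an expected number of queries bounded by the right-hand side of (\ref{est_3}) with $\Lambda=\max\{1,LR/\sqrt\varepsilon\}$.
\end{Cor}

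\section{\large Proof of the Main Theorems}\label{sec:proofs}
We use without comment the convexity, weak lower semicontinuity, chain rule and data processing inequality for relative entropy. We also need the following classical results.
\begin{itemize}
\item[(F1)] If $\phi$ is $\rho$-integrable, then $\int\phi\,d\rho\leq H(\rho|m)+\log\int e^\phi dm$. Moreover, $H(\rho|m)$ is the smallest constant for which this holds for all bounded measurable $\phi$. Pinsker's inequality reads $\TV(\rho,m)^2\leq H(\rho|m)/2$.
\item[(F2)] For $\mu=1$, Talagrand's inequality $W_2^2(\rho,\pi)\leq2H(\rho|\pi)$ holds \cite{BL}.
\item[(F3)] For $L$-Lipschitz $f$, $\int f d\gamma_d+\log\int e^{-f}d\gamma_d\leq L^2/2$ \cite{Ledoux}. For $\mu=1$ this says that $H(\gamma_d|\pi)\leq L^2/2$.
\item[(F4)] (Brenier and McCann, see \cite{Villani}, Theorems 2.12 and 4.8.) Let $\rho$ and $\nu$ be probability densities on $\real^n$ with finite second moments. There is a $\rho$-a.e. unique gradient $\nabla\varphi$ of a convex function which maps $\rho$ to $\nu$. It is optimal for $W_2$, and $\rho=\nu(\nabla\varphi)\det\nabla^2\varphi$ holds $\rho$-a.e. Here $\nabla^2\varphi$ is the density of the absolutely continuous part of the distributional Hessian $D^2\varphi$.
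\end{itemize}

\subsection{Gaussian bound for the entropy of the scheme}
Until the end of Section \ref{sec:thm1} we fix $\rho$ with $H_0:=H(\rho|\pi)<\infty$, take $X_0\sim\rho$, and run the process of Definition \ref{scheme} on all of $[0,T]$. By (F2), $Z_0\in L^2$. The flow $\Phi_t$ has an affine vector field, and a jump increases $|(z,v)|$ by at most $|\xi|$. Hence
\begin{align}\label{mom}
\sup_{t\leq T}\big(|Z_t|+|V_t|\big)\in L^2 .
\end{align}
Since $G(Z_t)\in\partial U(Z_t)$, the Lipschitz function $u\mapsto U(Z_u)-\langle G(Z_t),Z_u\rangle$ is minimal at $u=t$. It follows that
\begin{align}\label{chain}
\frac d{dt}U(Z_t)=\langle G(Z_t),V_t\rangle=\lambda\theta(Z_t)w(Z_t,V_t)\quad\text{for a.e. }t.
\end{align}

For $\theta\geq0$ and $a,b\in\real$, define
\begin{align*}
\beta(a,b)=\theta(a-b)^+,\qquad \alpha(a,b)=\beta(a,b)\wedge1,\qquad \ell(a,b)=(\beta(a,b)-1)^+{\bf 1}_{\{a>|b|\}}.
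\end{align*}
Thus $\alpha(w,\xi)$ is the jump probability in Definition \ref{scheme}. The weight $\ell$ will charge the part of the rate lost by truncation to those jumps which slow down a fast particle. The next bound is uniform in $w$.

\begin{Lem}\label{Lem_gauss}
If $0\leq\theta\leq1/(2B)$, then for all $w\in\real$ we have $\e_\xi[\alpha(\xi,w)e^{\ell(\xi,w)}]\leq3$ and
\begin{align*}
\mathcal D(\theta,w):=\theta w+\e_\xi\big[\alpha(\xi,w)e^{\ell(\xi,w)}\big]-\e_\xi\big[\alpha(w,\xi)(1+\ell(w,\xi))\big]\leq4e^{-B^2/2}.
\end{align*}
\end{Lem}
\begin{proof}
Let $\chi(\xi)=e^{|\xi|/B-1}{\bf 1}_{\{|\xi|>B\}}$. As $B\geq1$, we have $\chi(\xi)\leq e^{B(|\xi|-B)}$, and so $\e_\xi[\chi]\leq2e^{-B^2/2}$. Since $\theta w=\e_\xi[\beta(w,\xi)-\beta(\xi,w)]$,
\begin{align*}
\mathcal D(\theta,w)=\e_\xi\big[(\alpha e^\ell-\beta)(\xi,w)\big]+\e_\xi\big[(\beta-\alpha-\alpha\ell)(w,\xi)\big].
\end{align*}
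If $\ell(\xi,w)=0$, the first integrand is nonpositive. If $\ell(\xi,w)>0$, then $\xi>|w|$ and $1<\beta(\xi,w)\leq|\xi|/B$, so that $(\alpha e^\ell)(\xi,w)\leq\chi(\xi)$. This bounds the first integrand by $\chi$. It also gives $(\alpha e^\ell)(\xi,w)\leq1+\chi(\xi)$, which proves the first claim. Finally, $\alpha=1$ wherever $\ell>0$, so the second integrand equals
$$(\beta(w,\xi)-1)^+{\bf 1}_{\{w\leq|\xi|\}}\leq(|\xi|/B-1)^+\leq\chi(\xi).$$
Therefore $\mathcal D(\theta,w)\leq2\e_\xi[\chi]\leq4e^{-B^2/2}$.
\end{proof}

\begin{Lem}\label{Lem_ent}
Let $m=\Pi_A\otimes\gamma_n$. For all $t\in[0,T]$,
$$H\big(\law(Z_t,V_t)\,\big|\,m\big)\leq H_0+\delta.$$
\end{Lem}
\begin{proof}
In this proof $\theta=\theta(z)$ and $w=w(z,v)$. Jumps occur at rate $\bar\lambda(z,v)=\lambda\e_\xi[\alpha(w,\xi)]$. For measurable $\phi\geq0$ put
\begin{align*}
J\phi(z,v)=\lambda\e_\xi\big[(\alpha e^\ell)(w,\xi)\phi(z,v^\xi)\big],\qquad
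J^*\phi(z,v)=\lambda\e_\xi\big[(\alpha e^\ell)(\xi,w)\phi(z,v^\xi)\big].
\end{align*}
By Lemma \ref{Lem_gauss}, $\lambda^*:=J^*1\leq3\lambda$. Put also
\begin{align*}
Q_t\phi=e^{-\int_0^t\lambda^*\circ\Phi_udu}\,\phi\circ\Phi_t,\qquad Q_t^*\phi=e^{-\int_0^t\lambda^*\circ\Phi_{-u}du}\,\phi\circ\Phi_{-t}.
\end{align*}
Consider the $\sigma$-finite measure $m_0=e^{-\Psi(z)}dz\,\gamma_n(dv)$. For fixed $z$, the map $(v,\xi)\mapsto(v^\xi,w)$ preserves $\gamma_n\otimes\gamma_1$, so $J^*$ is the adjoint of $J$ with respect to $m_0$. The flow $\Phi_t$ preserves volume and the energy $\Psi(z)+|v|^2/2$, so $Q_t^*$ is the adjoint of $Q_t$.

Define a weight $M_t$ by
\begin{align*}
\log M_t=\sum_{\text{jumps in }[0,t]}\ell(w,\xi)+\int_0^t(\bar\lambda-\lambda^*)(Z_u,V_u)du+U(Z_0)-U(Z_t),
\end{align*}
where $w$ and $\xi$ are the normal velocities before and after the jump. Let $\e_m$ be the expectation for the process with initial law $m=\mathcal Z_A^{-1}e^{-U}m_0$. We decompose according to the number $j$ of jumps and the lengths $t_0,\dots,t_j$ of the intervals between them. The factor $e^{\int\bar\lambda}$ in $M_t$ cancels the probability of having no other jump. Hence, for $\phi\geq0$,
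\begin{align*}
\e_m[M_t\phi(Z_t,V_t)]
&=\frac1{\mathcal Z_A}\int\sum_{j\geq0}\int_{t_0+\dots+t_j=t}Q_{t_0}JQ_{t_1}\cdots JQ_{t_j}(e^{-U}\phi)\,dt_1\cdots dt_j\,dm_0\\
&=\int\phi\,\Big(\sum_{j\geq0}\int_{t_0+\dots+t_j=t}Q^*_{t_j}J^*\cdots Q^*_{t_1}J^*Q^*_{t_0}1\,dt_1\cdots dt_j\Big)dm .
\end{align*}
The last bracket is the total probability for the process which follows the reversed flow and has jump kernel $J^*$. Its jump rate is bounded, so the bracket equals $1$. Thus
\begin{align}\label{weighted}
\e_m[M_t\phi(Z_t,V_t)]=\int\phi\,dm .
\end{align}

We return to the initial law $\rho^A\otimes\gamma_n$. By (\ref{mom}), $\log M_t$ is integrable. Compensating the sum over jumps, and using (\ref{chain}), (\ref{theta}) and Lemma \ref{Lem_gauss}, we get
\begin{align*}
\e[\log M_t]=-\lambda\int_0^t\e\big[\mathcal D(\theta(Z_u),w(Z_u,V_u))\big]du\geq-\delta .
\end{align*}
By Proposition \ref{lift} (i), the law of the path has relative entropy $H_0$ with respect to the law of the path started from $m$. So (F1) and (\ref{weighted}) give, for bounded measurable $\phi$,
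$$\e[\phi(Z_t,V_t)]-\delta\leq\e[\phi(Z_t,V_t)+\log M_t]\leq H_0+\log\int e^\phi dm .$$
A second application of (F1) completes the proof.
\end{proof}

\subsection{Some auxiliary estimates}
The mean force exerted by the jumps is not $-G$, but it is a nonnegative multiple of $-G$. This is enough for a one-sided estimate against points of the epigraph $\{U=0\}$.

\begin{Lem}\label{Lem_force}
There is an adapted process $F$ such that $V_t-\int_0^tF_udu$ is a martingale and, for every $y\in\real^n$ with $U(y)=0$,
\begin{align}\label{oneside}
\langle F_t,Z_t-y\rangle\leq\Psi(y)-\Psi(Z_t)-\frac{U(Z_t)}{64}\Big(1+\frac{\langle G(Z_t),V_t\rangle}{AL}\Big).
\end{align}
The maps $t\mapsto V_t$ and $t\mapsto F_t$ are continuous in $L^2$, and the right-hand side of (\ref{oneside}) is continuous in $L^1$.
\end{Lem}
\begin{proof}
Compensation of the jumps gives $F_t=-\nabla\Psi(Z_t)-\kappa(Z_t,V_t)G(Z_t)$, where $\kappa=0$ if $G=0$, and otherwise
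$$\kappa=\e_\xi\big[(w-\xi)^+\min\{1/\theta,(w-\xi)^+\}\big]\geq0.$$
By the convexity of $\Psi$ and $U$, and since $U(y)=0$,
$$\langle F_t,Z_t-y\rangle\leq\Psi(y)-\Psi(Z_t)-\kappa(Z_t,V_t)U(Z_t).$$
It remains to show that $\kappa\geq(1+bw)/64$ on $\{U>0\}$, where $b=|G|/(AL)\in[1,\sqrt2]$. For $w<-1$ the right-hand side is negative. For $w\geq-1$ and $\xi\leq-2$, the integrand defining $\kappa$ is at least $w+2$. Since $\p(\xi\leq-2)>\sqrt2/64$ and $\sqrt2(w+2)\geq1+bw$, we obtain (\ref{oneside}).

The map $G$ is continuous at $(x,s)$ if $f$ is differentiable at $x$ and $f(x)\neq Ls$, hence Lebesgue almost everywhere. For fixed $t$, the vector $Z_t$ has a density by Lemma \ref{Lem_ent}, and almost surely there is no jump at $t$. The continuity statements now follow from (\ref{mom}), the bound $\kappa|G|\leq\lambda(1+|v|)$ and dominated convergence.
\end{proof}

For a convex function $\varphi:\real^n\to\real$ we write
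$$\mathcal B_\varphi(y',y)=\varphi(y')-\varphi(y)-\langle\nabla\varphi(y),y'-y\rangle\geq0,$$
using a Borel choice of subgradient where $\varphi$ is not differentiable.

\begin{Lem}\label{Lem_breg}
Let $\varphi_k\to\varphi$ locally uniformly, where all these functions are convex and finite on $\real^n$. Let $a_k\to a$ and $b_k\to b$ in $C^1_{loc}(\real^n;\real^n)$, let $0\neq h_k\to0$, and let $p\geq0$ be continuous. Then
\begin{align*}
\liminf_{k\to\infty}\frac1{h_k^2}\int\mathcal B_{\varphi_k}\big(z+h_ka_k(z),z+h_kb_k(z)\big)p(z)dz\geq\frac12\int\langle a-b,\nabla^2\varphi\,(a-b)\rangle p\,dz.
\end{align*}
\end{Lem}
\begin{proof}
Both integrands are nonnegative, so we may assume that $p$ has compact support. Put $u_k=a_k-b_k$ and $\Theta_{k,r}(z)=z+h_k(b_k(z)+ru_k(z))$ for $r\in[0,1]$. Fix an open ball containing the support of $p$. On this ball the maps $\Theta_{k,r}$ tend to the identity in $C^1$, uniformly in $r$, so they are diffeomorphisms onto their images for large $k$.

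If $\varphi_k$ is smooth, Taylor's formula and a change of variables show that the $k$-th term on the left equals $\int\mathrm{tr}(N_k\,dD^2\varphi_k)$, where
$$N_k=\int_0^1(1-r)\Big(\frac{p\,u_k\otimes u_k}{\det\nabla\Theta_{k,r}}\Big)\circ\Theta_{k,r}^{-1}\,dr$$
and the integrand is extended by zero. By mollification, this identity holds for every convex $\varphi_k$. The functions $N_k$ are continuous, have supports in a fixed compact set, and converge uniformly to $\frac12p\,(a-b)\otimes(a-b)$. The positive semidefinite measures $D^2\varphi_k$ converge to $D^2\varphi$ as distributions. Hence they have locally bounded mass and converge vaguely. We conclude by using $D^2\varphi\geq\nabla^2\varphi\,dz$.
\end{proof}

The next lemma bounds the second time derivative of the squared Wasserstein distance. For smooth Langevin and Hamiltonian dynamics this idea comes from \cite{Lu,MSWW,MW}. So does the way in which it yields entropy decay in Section \ref{sec:thm1}; see \cite{MSWW} for the triangular integration time. We prove a version which allows jumps and assumes no regularity of the transport maps.

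\begin{Lem}\label{Lem_virial}
Let $Z,V,F$ be adapted $\real^n$-valued processes on $[0,T]$ which are continuous in $L^2$. Assume that $Z_t=Z_0+\int_0^tV_udu$, that $V_t-\int_0^tF_udu$ is a martingale, that $V_0$ is centered and independent of $Z_0$, and that $S(Z_t)$ is finite for all $t$. Let $\nu$ be a bounded probability density with bounded support. Let $k,R:[0,T]\to\real$ be upper semicontinuous functions such that
\begin{align*}
H\big(\law(Z_t,V_t)\,\big|\,\law(Z_t)\otimes\gamma_n\big)\leq k(t),\qquad \e[\langle F_t,Z_t-Y\rangle]\leq R(t)
\end{align*}
for every $Y\sim\nu$ defined on an extension of the probability space. Then
\begin{align}\label{virial}
0\leq\frac12W_2^2(\law(Z_0),\nu)+\int_0^T(T-t)\big\{2k(t)+R(t)+S(Z_t)-S(\nu)\big\}dt .
\end{align}
\end{Lem}
\begin{proof}
Let $\Gamma\sim N(0,\sigma^2I)$ be independent of the processes, and let $p$ be its density. The vector $\tilde Z_t=Z_t+\Gamma$ has the bounded, smooth and positive density $\rho_t(z)=\e[p(z-Z_t)]$. The function $\omega(t)=\frac12W_2^2(\rho_t,\nu)$ is continuous.

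\emph{Step 1.} Fix $t$. For $t+h\in[0,T]$, let $\varphi_h$ be the convex function given by (F4) for the pair $(\rho_{t+h},\nu)$, normalized by $\varphi_h(0)=0$. These functions are finite and uniformly Lipschitz, because $\rho_{t+h}>0$ and $\nu$ has bounded support. If they converge locally uniformly along a sequence $h\to0$, then their gradients converge almost everywhere. Since $\rho_{t+h}\to\rho_t$ in $L^1$, the gradient of the limit maps $\rho_t$ to $\nu$. By the uniqueness in (F4), $\varphi_h\to\varphi_0$ locally uniformly.

Set $Y=\nabla\varphi_0(\tilde Z_t)$, $V^h=(Z_{t+h}-Z_t)/h$ for $h\neq0$, $V^0=V_t$, and
$$b_h(z)=\e[V^hp(z-Z_t)]/\rho_t(z).$$
Then $b_h(\tilde Z_t)=\e[V^h|\tilde Z_t]$. As $h\to0$ we have $V^h\to V_t$ in $L^2$, and so $b_h\to b_0$ in $C^1_{loc}$. Put $\bar Z_h=\tilde Z_t+hb_h(\tilde Z_t)=\e[\tilde Z_{t+h}|\tilde Z_t]$ and
$$I_h=\e[\varphi_h(\tilde Z_{t+h})-\varphi_h(\bar Z_h)]=\e[\mathcal B_{\varphi_h}(\tilde Z_{t+h},\bar Z_h)]\geq0 .$$
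Let $\varphi_h^*$ be the Legendre transform of $\varphi_h$. Since $\nabla\varphi_h$ is optimal and $Y\sim\nu$,
$$\omega(t+h)=\e\Big[\frac12|\tilde Z_{t+h}|^2+\frac12|Y|^2-\varphi_h(\tilde Z_{t+h})-\varphi_h^*(Y)\Big].$$
Young's inequality gives $\e[\varphi_h(\bar Z_h)+\varphi_h^*(Y)]\geq\e[\langle\bar Z_h,Y\rangle]=\e[\langle\tilde Z_{t+h},Y\rangle]$. Therefore
\begin{align}\label{step1}
\omega(t+h)&\leq\frac12\e[|\tilde Z_{t+h}-Y|^2]-I_h\nonumber\\
&=\omega(t)+\e[\langle Z_{t+h}-Z_t,\psi(Z_t)\rangle]+\frac{h^2}2\e[|V^h|^2]-I_h,
\end{align}
where $\psi(z)=z-\e[\nabla\varphi_0(z+\Gamma)]$. The map $\psi$ is Lipschitz, because $\nabla\varphi_0$ is bounded. For $t=0$, (\ref{step1}) and the assumption on $V_0$ give
\begin{align}\label{initial}
\omega(h)\leq\omega(0)+o(h),\qquad h\downarrow0.
\end{align}

\emph{Step 2.} Let $0<t<T$ and $\Sigma=\nabla^2\varphi_0(\tilde Z_t)$. Integrating out $\Gamma$, we have
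$$I_h=\e\Big[\int\mathcal B_{\varphi_h}\big(z+hV^h,z+hb_h(z)\big)p(z-Z_t)dz\Big].$$
Every sequence $h\to0$ has a subsequence along which $V^h\to V_t$ almost surely. Hence Lemma \ref{Lem_breg} and Fatou's lemma yield
\begin{align}\label{gap}
\liminf_{h\to0}\frac{2I_h}{h^2}\geq I:=\e\big[\langle V_t-b_0(\tilde Z_t),\Sigma(V_t-b_0(\tilde Z_t))\rangle\big].
\end{align}
By (F4), $\det\Sigma=\rho_t(\tilde Z_t)/\nu(Y)$. So $\Sigma$ is positive definite and $\e[\log\det\Sigma]=S(\nu)-S(\tilde Z_t)$, where both entropies are finite.

Let $\tilde k$ be the mean relative entropy of $\law(V_t|\tilde Z_t)$ with respect to $\gamma_n$. By data processing, $\tilde k\leq k(t)$. The mean relative entropy of the same conditional law with respect to $N(b_0(\tilde Z_t),\Sigma^{-1})$ is nonnegative, and it equals $\tilde k-\frac12\e[|V_t|^2]+\frac12I-\frac12\e[\log\det\Sigma]$. Thus
\begin{align}\label{gibbs}
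I\geq\e[|V_t|^2]-2k(t)+S(\nu)-S(\tilde Z_t).
\end{align}

\emph{Step 3.} As $u\downarrow0$, we have $\|V_{t+u}-V_{t-u}\|_{L^2}\to0$ and $\|\psi(Z_t)-\psi(Z_{t-u})\|_{L^2}=O(u)$. Using the martingale property and the continuity of $F$, we get
\begin{align*}
\e[\langle V_{t+u}-V_{t-u},\psi(Z_t)\rangle]&=\int_{t-u}^{t+u}\e[\langle F_r,\psi(Z_{t-u})\rangle]dr+o(u)\\
&=2u\,\e[\langle F_t,Z_t-Y\rangle]+o(u).
\end{align*}
Integration over $u\in[0,h]$ gives $\e[\langle Z_{t+h}+Z_{t-h}-2Z_t,\psi(Z_t)\rangle]\leq h^2R(t)+o(h^2)$. We add (\ref{step1}) for $h$ and $-h$, and apply (\ref{gap}) and (\ref{gibbs}). The terms $\e[|V_t|^2]$ cancel, and we obtain
\begin{align}\label{second}
\limsup_{h\downarrow0}\frac{\omega(t+h)+\omega(t-h)-2\omega(t)}{h^2}\leq 2k(t)+R(t)+S(\tilde Z_t)-S(\nu).
\end{align}

\emph{Step 4.} The formula $S(Z)=\frac12\e[|Z|^2]+\frac n2\log(2\pi)-H(\law(Z)|\gamma_n)$ shows that $S$ is upper semicontinuous on $L^2$ and bounded above on bounded subsets of $L^2$. So the right-hand side of (\ref{second}) is upper semicontinuous on $[0,T]$, and it is the decreasing limit of continuous functions $c_j$.

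The continuous function $\omega(t)-\int_0^t(t-u)c_j(u)du$ has a nonpositive upper symmetric second derivative on $(0,T)$. It is therefore concave, by Schwarz's theorem, and by (\ref{initial}) it is nonincreasing. Hence
$$0\leq\omega(T)\leq\omega(0)+\int_0^T(T-t)c_j(t)dt.$$
We let $j\to\infty$ by monotone convergence, and then $\sigma\to0$ by the reverse Fatou lemma. This proves (\ref{virial}).
\end{proof}

\subsection{Proof of Theorem \ref{Main_1}}\label{sec:thm1}
We may assume that $H_0<\infty$. Put $H_t=H(\law(X_t)|\pi)$, which is lower semicontinuous in $t$. By convexity,
$$H(\rho P|\pi)\leq\bar H:=\frac2{T^2}\int_0^T(T-t)H_t\,dt .$$
Proposition \ref{lift} (i) gives $H_t\leq H(\law(Z_t)|\Pi_a)$ for every $a>1$. Thus Lemma \ref{Lem_ent} and the chain rule imply that
\begin{align*}
0\leq H\big(\law(Z_t,V_t)\,\big|\,\law(Z_t)\otimes\gamma_n\big)\leq k(t):=H_0+\delta-H_t .
\end{align*}
In particular $H_t\leq H_0+\delta$, which proves (\ref{est_1}). The function $k$ is upper semicontinuous, and $S(Z_t)$ is finite by Lemma \ref{Lem_ent} and (\ref{mom}).

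Let $\nu$ be $\Pi_\infty$ conditioned on a large ball $E$ centered at the origin. Then $U=0$ holds $\nu$-a.e., and
$$S(\nu)=\int\Psi d\nu+\log\mathcal Z_\infty+\log\Pi_\infty(E).$$
By Lemma \ref{Lem_force}, we can apply Lemma \ref{Lem_virial} with
\begin{align*}
R(t)=\int\Psi d\nu-\e[\Psi(Z_t)]-\frac{\e[U(Z_t)]}{64}-\frac{\eta(t)}{64AL},\qquad \eta(t):=\e[U(Z_t)\langle G(Z_t),V_t\rangle].
\end{align*}
Take $a=A/64$. Since
$$H(\law(Z_t)|\Pi_a)=-S(Z_t)+\e[\Psi(Z_t)]+\frac{\e[U(Z_t)]}{64}+\log\mathcal Z_a$$
and $\log(\mathcal Z_a/\mathcal Z_\infty)\leq1/(a-1)$, we have
\begin{align*}
R(t)+S(Z_t)-S(\nu)\leq-H_t+\frac1{a-1}-\log\Pi_\infty(E)-\frac{\eta(t)}{64AL}.
\end{align*}
By (\ref{chain}), $2\eta(t)$ is the derivative of $\e[U(Z_t)^2]$. Hence, by Proposition \ref{lift} (ii),
\begin{align*}
2\int_0^T(T-t)\eta(t)dt=\int_0^T\e[U(Z_t)^2]dt-T\,\e[U(Z_0)^2]\geq-T .
\end{align*}
We insert these estimates in (\ref{virial}) and let $E$ increase to $\real^n$, so that $\nu\to\Pi_\infty$ in $W_2$. Using Proposition \ref{lift} (ii) again, and $T/(128AL)\leq1/A$, we arrive at
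\begin{align*}
0\leq3H_0+\frac7A+\frac{T^2}2\Big(2H_0+2\delta-3\bar H+\frac1{a-1}\Big).
\end{align*}
With $T=5$, $A=2000$ and $a=31.25$, this becomes
\begin{align*}
\bar H\leq\Big(\frac23+\frac2{25}\Big)H_0+\frac23\delta+\frac1{3(a-1)}+\frac{14}{75A}\leq\frac34H_0+\delta+\frac1{80},
\end{align*}
which proves (\ref{est_2}). \qed

\subsection{Proof of Theorem \ref{Main_2}}
After rescaling we have $\mu=1$ and $L=\Lambda$. Set
$$N=\lceil4\log(512L^2/\varepsilon)\rceil,\qquad K=\lceil\log_2(2/\varepsilon)\rceil,$$
and let $B$ be the smallest positive integer for which $\delta\leq\varepsilon^2/(32N)$. By (\ref{param}), $B\leq C\sqrt{\log(L/\varepsilon)}$. We perform $KN$ rounds, starting from $\gamma_d$. The expected number of queries is at most $KN(1+\lambda T)$, which is bounded by the right-hand side of (\ref{est_3}).

Put $\rho_j=\gamma_dP^{jN}$ and $t_j=\TV(\rho_j,\pi)$. We have to show that $t_K\leq\varepsilon$. From (\ref{est_1}), (F3) and Pinsker's inequality, we get for $j\leq K$
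\begin{align}\label{apriori}
H(\rho_j|\pi)\leq\frac{L^2}2+1,\qquad\TV(\pi P^N,\pi)\leq\sqrt{N\delta/2}\leq\frac\varepsilon8 .
\end{align}
We claim that
\begin{align}\label{halve}
\TV(\rho_jP^N,\pi P^N)\leq\max\{t_j/2,\varepsilon/8\}.
\end{align}
This is clear if $t_j\leq\varepsilon/8$. Otherwise let $u=d\rho_j/d\pi$, and consider the probability measures $\rho_\pm=t_j^{-1}(u-1)^\pm\pi$, so that $\rho_j-\pi=t_j(\rho_+-\rho_-)$. Since $\int u\log^+u\,d\pi\leq H(\rho_j|\pi)+1$, we have
$$H(\rho_\pm|\pi)\leq\log\frac1{t_j}+\frac{H(\rho_j|\pi)+1}{t_j}\leq\frac{32L^2}{\varepsilon}.$$
We iterate (\ref{est_2}) and use $\delta\leq1/512$ to obtain
$$H(\rho_\pm P^N|\pi)\leq\Big(\frac34\Big)^N\frac{32L^2}\varepsilon+4\Big(\frac1{80}+\delta\Big)\leq\frac1{16}+\frac1{16}.$$
By Pinsker's inequality, $\TV(\rho_\pm P^N,\pi)\leq1/4$. Hence $\TV(\rho_+P^N,\rho_-P^N)\leq1/2$, and (\ref{halve}) follows.

Now (\ref{apriori}) and (\ref{halve}) give $t_{j+1}\leq t_j/2+\varepsilon/4$. Therefore $t_K\leq2^{-K}+\varepsilon/2\leq\varepsilon$. \qed

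\subsection{Proof of Theorem \ref{Main_3}}
We take the family of functions and the counting argument which Garg, Kothari, Netrapalli and Sherif \cite{GKNS} used for optimization, and we show that one sample identifies the function. Let $\mu=1$, $L\geq4$ and $k=\min\{d,\lfloor L/4\rfloor\}$. For $\zeta\in\{-1,1\}^k$ define
$$f_\zeta(x)=L\max_{i\leq k}\zeta_ix_i,$$
and let $\pi_\zeta$ be the corresponding measure (\ref{target}).

Let $\phi_1$ and $F_1$ be the density and the distribution function of $\gamma_1$. Under $\pi_\zeta$, the variable $\max_i\zeta_ix_i$ has a density $p(r)\propto e^{-Lr}\phi_1(r)F_1(r)^{k-1}$. The ratio $\phi_1/F_1$ is decreasing, and it is less than $2$ at $-1$. So for $r\geq-1$,
$$(\log p)'(r)\leq-L+1+2(k-1)\leq-2 .$$
It follows that $\int_0^\infty p\leq e^{-2}\int_{-1}^\infty p\leq e^{-2}$. Hence, with $\pi_\zeta$-probability at least $1-e^{-2}$, we have $\zeta_i=-\mathrm{sign}(x_i)$ for all $i\leq k$. An algorithm with error $\varepsilon\leq1/4$ thus recovers $\zeta$ with probability at least $3/4-e^{-2}>3/5$.

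We now choose the subgradient. Given $x$, order the indices $i\leq k$ by decreasing $|x_i|$, breaking ties by index. Inspect the signs $\zeta_i$ in this order, and stop at the first index with $\zeta_ix_i\geq0$, or at the last index if there is none. The index $i$ at which we stop maximizes $\zeta_ix_i$. So $L\zeta_i$ times the $i$-th basis vector is a subgradient, and the answer to the query is determined by $x$ and the inspected signs.

Let $\zeta$ be uniformly distributed, and let $q$ be the expected number of queries. Conditionally on the past, the signs not yet inspected are independent and uniform. Each newly inspected sign therefore ends the current query with probability at least $1/2$, and the expected number of signs ever inspected is at most $2q$. By Markov's inequality, all $k$ signs are inspected with probability at most $2q/k$. On the complementary event, the conditional probability of recovering $\zeta$ is at most $1/2$. Hence $3/5\leq1/2+q/k$, and
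$$q\geq\frac k{10}\geq\frac{\min\{d,L\}}{80}.$$
This completes the proof. \qed

\subsection{Proof of Corollary \ref{Main_4}}
Let $\pi$ be given by (\ref{target}) with $\mu=\varepsilon/R^2$. Both $\pi$ and $\pi_0$ dominate the measure $e^{-\mu|x|^2/2}\pi_0$, whose mass is at least $1-\mu R^2/2$. Hence $\TV(\pi,\pi_0)\leq\varepsilon/2$, and it suffices to apply Theorem \ref{Main_2} with accuracy $\varepsilon/2$. \qed

\subsection{Proof of Proposition \ref{lift}}\label{Appe}
(i). The bijection $(x,s)\mapsto(x,r)$ with $r=Ls-f(x)$ transforms $e^{-\Psi(z)-a(f(x)-Ls)^+}dz$ into
$$L^{-1}e^{-f(x)-|x|^2/2}dx\;e^{-r-ar^-}dr .$$
The second factor has mass $a/(a-1)$. For $a=\infty$ it is replaced by $q_\infty(r)dr$, which has mass $1$. In these coordinates $\Pi_a=\pi\otimes q_a$ and $\rho^a=\rho\otimes q_a$, and all the claims follow.

\noindent
(ii). Let $E_1,E_2$ be independent standard exponential variables. Independently of them, set $(r,r')=(E_1,E_1)$ with probability $1-1/A$, and $(r,r')=(-E_2/(A-1),E_1)$ with probability $1/A$. Then $r\sim q_A$, $r'\sim q_\infty$ and $\e[|r-r'|^2]\leq6/A$. Moreover,
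$$\int U^2d\rho^A=A^2\e[(r^-)^2]=\frac{2A}{(A-1)^2}\leq1.$$
Let $(X,X')$ be an optimal coupling of $\rho$ and $\pi$, independent of $(r,r')$. Since $f$ is $L$-Lipschitz and $L\geq1$,
\begin{align*}
W_2^2(\rho^A,\Pi_\infty)\leq\e\Big[|X-X'|^2+\frac{|f(X)-f(X')+r-r'|^2}{L^2}\Big]\leq3W_2^2(\rho,\pi)+\frac{12}A .
\end{align*}
We conclude by (F2). \qed

\end{document}
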